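# FOURIER–MUKAI TRANSFORMS AND A TORELLI THEOREM FOR INSTANTONS ON K3 SURFACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, as hyperkähler manifolds with their $L^2$ metrics, the moduli spaces of irreducible instantons on K3 surfaces whose Mukai vector is primitive and of positive square. The Ricci-flat metric on the surface and the rank are arbitrary. The Mukai vector and a positive three-plane in the Mukai lattice form a complete invariant. Every isomorphism between two such spaces is a twisted Fourier–Mukai transform, possibly followed by dualization.

## 1. Introduction and preliminaries

Integral transforms can preserve the metric on a moduli space as well as the stability of the bundles it parametrizes. The model is the Nahm transform on flat four-tori, which Braam and van Baal [9] showed to be an isometry for the $L^2$ metrics.

For K3 surfaces, building on Mukai's work [26], Bartocci, Bruzzo and Hernández Ruipérez [1] constructed an invertible transform taking instantons to instantons. They also computed the class of the $L^2$ metric on the dual surface. The preservation of slope stability was later studied in greater generality by Huybrechts [17] and Yoshioka [28], and Y. Li [23] developed the differential geometry of Mukai duality. On physical grounds, Dijkgraaf [12] described the hyperkähler geometry of instanton moduli spaces by periods in the Mukai lattice.

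These works produce or predict dualities. Here we determine all of them. The closest result is due to Bayer and Macrì [3]. Using Markman's form of the Torelli theorem [25], they decide when two compact moduli spaces of stable objects are birational. Instanton moduli spaces are usually noncompact and incomplete, so Calabi's uniqueness theorem does not apply to them. Nor is it clear that an isometry between them is algebraic for any complex structure. These are the two difficulties we address.

Throughout, a K3 surface $X$ carries a hyperkähler metric, and $\Sigma\subset H^2(X,\mathbb R)$ is the space of self-dual harmonic forms. The metric is scaled so that the Kähler forms $\omega_I$ of its complex structures are the unit vectors of $\Sigma$. The Mukai lattice is $\Lambda=H^\bullet(X,\mathbb Z)$, with
$$\langle(a,b,c),(a',b',c')\rangle=bb'-ac'-ca'.$$

A vector $v=(r,c,s)$ with $r\ge2$ is the Mukai vector of a smooth hermitian bundle. We denote by $M(X,v)$ the moduli space of irreducible anti-selfdual connections on the associated $PU(r)$-bundle, with its $L^2$ metric. For $\beta\in H^2(X,\mathbb C)$ we set
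$$\beta^\sharp=(0,\beta,\beta\cdot c/r),\qquad \Pi=\Sigma^\sharp .$$
Thus $\Pi$ is a positive three-plane orthogonal to $v$. We call $(X,v)$ *admissible* if $v$ is primitive, $v^2=2n-2>0$, and $M(X,v)$ is not empty.

Our first result characterizes the $L^2$ metric without reference to connections.

**Theorem 1.** *Let $(X,v)$ be admissible, and let $I$ be a complex structure for which $X$ is projective. Then $(M(X,v),I)$ is Zariski open in a projective manifold $\widetilde M$ of $K3^{[n]}$ type. The $L^2$ Kähler form extends to $\widetilde M$ as a closed positive current, whose class is the image of $\omega_I^\sharp$ under the Mukai homomorphism. It is the only such current in this class which solves the Ricci-flat Monge–Ampère equation.*

From this we deduce that the metric depends only on the pair $(v,\Pi)$.

**Theorem 2.** *Let $(X,v)$ and $(X',v')$ be admissible. If there is an isometry $\gamma\colon\Lambda\to\Lambda'$ with $\gamma(v)=v'$ and $\gamma(\Pi)=\Pi'$, then $M(X,v)$ and $M(X',v')$ are isomorphic hyperkähler manifolds.*

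The main result is the converse.

**Theorem 3.** *Let $(X,v)$ and $(X',v')$ be admissible, and let $f\colon M(X,v)\to M(X',v')$ be an isomorphism of hyperkähler manifolds. Then there is an isometry $\gamma$ as in Theorem 2, and $f$ is a Fourier–Mukai isomorphism, possibly followed by dualization. If $M(X,v)$ is not flat, this holds for every Riemannian isometry $f$.*

For instance, a moduli space of $SU(r)$-instantons of charge prime to $r$ on a generic K3 surface determines the rank, the charge and the Ricci-flat metric of the surface. For special metrics, on the other hand, a single hyperkähler manifold can parametrize instantons of infinitely many different ranks (Section 4.4).

The terms used above have the following meaning.

**Definition 1.** An *isomorphism* of hyperkähler manifolds is an isometry which carries one sphere of complex structures onto the other. It is a *Fourier–Mukai isomorphism* if, for some projective complex structures on $X$ and $X'$, it is the map induced on stable twisted bundles by a twisted Fourier–Mukai equivalence. *Dualization* is the isomorphism $M(X,v)\to M(X,v^\vee)$ taking a connection to its dual, where $(a,b,c)^\vee=(a,-b,c)$.

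A *root* is an integral class of square $-2$. We write $\varrho=(0,0,1)$ and
$$N=\Lambda\cap\Pi^\perp .$$
The lattice $N$ contains $v$ and $\varrho$, and is nondegenerate with exactly one positive direction.

## 2. Instantons and stability conditions

We fix an admissible pair $(X,v)$ and write $M=M(X,v)$.

### 2.1. The hyperkähler structure

Let $\mathbb F$ be the curvature of the universal $PU(r)$-connection on $X\times M$. Donaldson's map
$$\mu\colon H^2(X,\mathbb Q)\to H^2(M,\mathbb Q),\qquad \mu(\beta)=\Big[\frac1{8\pi^2}\int_X\operatorname{tr}(\mathbb F\wedge\mathbb F)\wedge\beta\Big],$$
depends only on the topology of the universal bundle. We use the following standard facts.

**G1.** The space $M$ is a hyperkähler manifold of real dimension $4n$, whose complex structures are induced by those of $X$. After multiplying the $L^2$ metric by a universal constant, its Kähler forms satisfy $[\Omega_I]=\mu(\omega_I)$. See [22], [13], and the computation in [1, Proposition 6].

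**G2.** The Hitchin–Kobayashi correspondence identifies $(M,I)$ with the moduli space of $\omega_I$-stable holomorphic $\mathbb P^{r-1}$-bundles of the given topological type, compatibly with universal bundles [24]. If $IJ=K$, the form $\Omega_J+i\Omega_K$ is a constant multiple of Mukai's symplectic form.

**G3.** For a fixed complex structure, the set of stable bundles depends only on the position of the Kähler class relative to a locally finite family of hyperplanes $\xi^\perp$, with $\xi$ integral of type $(1,1)$. The usual proof [18, §4.C] rests on the Bogomolov inequality and the Hodge index theorem, and applies to twisted sheaves on Kähler surfaces.

### 2.2. Twisted sheaves and moduli of complexes

A rational class $h$ with $h^2>0$ projects to a positive multiple of some $\omega_I$. Then $h$ is of type $(1,1)$ on $X_I$, so that $X_I$ is projective. We fix any $I$ for which $X_I$ is projective, and complete it to a triple with $IJ=K$.

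The class $B=c/r$ defines a Brauer class $\alpha$ on $X_I$. It also defines a Hodge structure on $\Lambda$, whose $(2,0)$-part is spanned by $(\omega_J+i\omega_K)^\sharp$ [20]. The bundles in G2 are the projectivizations of the slope stable $\alpha$-twisted vector bundles with twisted Mukai vector $v$. If $N_I$ is the lattice of integral $(1,1)$-classes of $\Lambda$, then
$$N=\{x\in N_I:\langle\omega_I^\sharp,x\rangle=0\}.$$

Let $\operatorname{Stab}$ be the distinguished component of the space of stability conditions on $D^b(X_I,\alpha)$. We regard central charges as vectors of $N_I\otimes\mathbb C$. We need four known results.

**B1** ([10], [19]; see [3, §2]). Consider the vectors whose real and imaginary parts span a positive plane orthogonal to no root of $N_I$. The central charge makes $\operatorname{Stab}$ a covering of a connected component of this set. Stability of an object is an open condition on $\operatorname{Stab}$, and semistability is a closed one.

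**B2** ([21], [10], [19]; see [3, §2]). Suppose that a Hodge isometry of twisted Mukai lattices takes the central charge of $\sigma\in\operatorname{Stab}$ to that of $\sigma'\in\operatorname{Stab}'$. Then it is induced by a twisted Fourier–Mukai equivalence taking $\sigma$ to $\sigma'$.

**B3** ([27], [2, §§6–7]). Let $a\in N_I$ be primitive with $a^2\ge-2$, and let $\tau$ be generic. The moduli space $M_\tau(a)$ of $\tau$-stable objects is a nonempty projective manifold of dimension $a^2+2$. If $a^2=0$, it is a K3 surface, and its twisted universal family is the kernel of an equivalence. If $a^2>0$, it is of $K3^{[n]}$ type, with $2n=a^2+2$, and the Mukai homomorphism
$$\theta_\tau\colon a^\perp\to H^2(M_\tau(a),\mathbb Z)$$
is a Hodge isometry for the Beauville–Bogomolov form $q$, compatible with equivalences.

**B4** ([2, Theorems 4.1 and 4.4]). Let $\tau$ lie in a chamber for $v$ whose closure contains $\sigma$, and let $y\in N_I\otimes\mathbb R$ represent $\operatorname{Im}(Z_\sigma/Z_\sigma(v))$. Then one of the classes $\pm\theta_\tau(y)$ is nef. It has degree zero on a curve exactly when the general objects on the curve are S-equivalent for $\sigma$.

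### 2.3. Instantons as stable objects of phase zero

Let $\mathcal C$ be the component of the positive cone of $N\otimes\mathbb R$ which contains $v$. The hyperplanes orthogonal to the roots of $N$ divide it into convex open chambers. For $u\in\mathcal C$ consider the central charge
$$Z_u=\langle u+i\omega_I^\sharp,\ \cdot\ \rangle\colon N_I\to\mathbb C .$$

The orthogonal projection $\eta$ of $\omega_I$ to $\operatorname{NS}(X_I)\otimes\mathbb R$ is ample, and $\eta^\sharp$ defines the same functional on $N_I$ as $\omega_I^\sharp$. For large $t$, tilting the category of twisted sheaves at slope zero gives a stability condition with central charge $\exp(B+it\eta)$; see [10, §§10–11] and [19]. After division by $t$ this charge is $Z_{u_0}$, where
$$u_0=t^{-1}\big(e^B-\tfrac12t^2\eta^2\varrho\big)\in\mathcal C .$$
Let $\mathcal C_0$ be the chamber of $u_0$. By B1 this stability condition extends to a continuous family $\sigma_u$, $u\in\mathcal C_0$, with central charges $Z_u$.

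At $u_0$, the next lemma is Huybrechts' description of minimal objects [17].

**Lemma 1.** *For every $u\in\mathcal C_0$, the $\sigma_u$-stable objects of phase zero are the shifts $\mathcal O_x[-1]$ of points and the slope stable twisted bundles with Mukai vector in $N$. In particular, those of class $v$ are the points of $M$.*

*Proof.* At $u_0$, the semistable objects of phase zero are the complexes with $H^0$ slope semistable of degree zero, $H^1$ of finite length, and no other cohomology. If $H^1\ne0$, such a complex has a quotient $\mathcal O_x[-1]$. A sheaf $F$ has as subobjects $(F^{\vee\vee}/F)[-1]$ and all its saturated subsheaves of degree zero. So only the listed objects can be stable, and the shifts of points are stable.

Let $F$ be a stable bundle with a subobject $A$ and quotient $Q$. Then $H^1(Q)=0$, and
$$0\to H^0(A)\to F\to H^0(Q)\to H^1(A)\to0$$
is exact. If $H^0(A)=0$, the reflexivity of $F$ gives $A=0$. Otherwise $H^0(A)$ has full rank, so that $Q=0$.

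Now move $u$ along a segment in $\mathcal C_0$. Since $Z_u$ is real on $N$, an object of phase zero keeps that phase as long as it is semistable. Suppose that a stable object first ceases to be stable at $u_1$. It is then strictly semistable, and its Jordan–Hölder factors have classes in $N$. They remain stable of phase zero near $u_1$. The object was therefore strictly semistable just before $u_1$, a contradiction. ∎

We call a class *simple* if it is the Mukai vector of a stable object of phase zero. For two nonisomorphic such objects, the Mukai pairing is the dimension of $\operatorname{Ext}^1$. Hence
$$\langle p,a\rangle\ge0\quad\text{if $p$ and $a$ are simple and $p^2\ge0$.}\tag{1}$$
This applies to $p=v$.

**Lemma 2.** *The vector $v$ lies in the closure of $\mathcal C_0$. There is no isotropic $w\in N$ with $\langle v,w\rangle=1$.*

*Proof.* Let $\delta\in N$ be a root with $\langle u_0,\delta\rangle>0$. By B1 and B3 it is the class of a $\sigma_{u_0}$-semistable object of phase zero. It is thus a sum of simple classes, and $\langle v,\delta\rangle\ge0$ by (1). This proves the first claim.

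Suppose that $w$ exists. It is primitive, and $\langle u_0,w\rangle>0$. Choose $\tau$ generic and close to $\sigma_{u_0}$. The objects $P_y$ parametrized by the K3 surface $M_\tau(w)$ are $\sigma_{u_0}$-semistable of phase zero.

Let $E\in M$. If $E$ were a Jordan–Hölder factor of some $P_y$, then (1) would give $\langle v,w\rangle\ge v^2\ge2$. So there are no nonzero morphisms between $E$ and $P_y$ in either direction. It follows that $\operatorname{Ext}^i(P_y,E)$ vanishes for $i\neq1$ and has dimension one for $i=1$. The equivalence of B3 therefore takes $E$ to a shifted twisted line bundle. Such an object is rigid, whereas $\dim\operatorname{Ext}^1(E,E)=2n$. ∎

### 2.4. The boundary of the moduli space

Fix $u\in\mathcal C_0$ and a generic $\tau$ close to $\sigma_u$. Put $\widetilde M=M_\tau(v)$ and $\theta=\theta_\tau$. By Lemma 1, $M$ is a Zariski open subset of $\widetilde M$; in particular it is connected.

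We choose the sign of $\theta$ so that $\theta(x)$ is the degree two part of $\int_X\operatorname{ch}(\mathcal E)\sqrt{\operatorname{td}X}\,x^\vee$, where $\mathcal E$ is the twisted universal family. On $X\times M$ its twisted Chern character has the form
$$e^{B+b}\Big(r-\frac1{8\pi^2}\operatorname{tr}\mathbb F^2+\cdots\Big),\qquad b\in H^2(M,\mathbb Q).$$
Since $(\beta^\sharp)^\vee=-e^{-B}\beta$, we obtain
$$\theta(\beta^\sharp)|_M=\mu(\beta).\tag{2}$$

**Lemma 3.** *Let $F$ be strictly $\sigma_u$-semistable of phase zero and class $v$. Let $p_1,\dots,p_k$ be the classes of its nonrigid Jordan–Hölder factors, listed with repetitions. Then $\sum_j(p_j^2+2)\le2n-2$.*

*Proof.* By (1) we have $v^2\ge\sum_j\langle v,p_j\rangle$. It is therefore enough to prove that $\langle v,p\rangle\ge p^2+2$ for each $p=p_j$.

If $p^2=0$, then $\langle v,p\rangle\ne0$ because $N\cap v^\perp$ is negative definite, and $\langle v,p\rangle\ne1$ by Lemma 2.

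If $p^2>0$, set $b=v-p$ and $m=\langle p,b\rangle$. The class $b$ is a nonzero sum of simple classes. So $m\ge0$, and $b^2=\langle v,b\rangle-m\ge-m$. Suppose that $m\le1$. Then $b^2\ge0$, the lattice being even. Since $N\cap p^\perp$ is negative definite, $m=1$. The Hodge index inequality $p^2b^2\le m^2$ now gives $b^2=0$. Then $\langle v,b\rangle=1$, contrary to Lemma 2. Hence $m\ge2$. ∎

**Proposition 1.** *There is a birational morphism $\pi\colon\widetilde M\to\overline M$ to a normal projective variety which embeds $M$ as an open subset, with complement of codimension at least two. The kernel $R$ of $H^2(\widetilde M,\mathbb R)\to H^2(M,\mathbb R)$ lies in $\theta(N\cap v^\perp)\otimes\mathbb R$. In particular, $R$ is negative definite and orthogonal to $\theta(\Pi)$.*

*Proof.* By B4 one of the classes $\ell=\pm\theta(\eta^\sharp)$ is nef, and it is big since $q(\ell)>0$. By the base point free theorem for real divisors [6, Theorem 3.9.1], there is a birational morphism $\pi$ onto a normal projective variety which contracts exactly the curves of $\ell$-degree zero. By B4 no such curve meets $M$. So $\pi$ is an open embedding on $M$, by Zariski's Main Theorem.

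Let $D\subset\widetilde M\setminus M$ be a prime divisor. After a generically finite base change, a Jordan–Hölder filtration of its generic object spreads out to a family. By Lemma 3 the factors depend on at most $2n-2$ parameters, while $\dim D=2n-1$. So $D$ is covered by curves of S-equivalent objects, and is contracted by $\pi$. This proves the statement on the codimension.

We also get $\ell^{2n-1}\cdot D=0$, whence $q(\ell,D)=0$ by the Fujiki relation. Thus $\theta^{-1}(D)\in N_I$ is orthogonal to $\omega_I^\sharp$, and lies in $N$. Finally, these divisors span $R$. ∎

## 3. The $L^2$ metric as a Ricci-flat current

We keep the notation of Section 2.4. The identification of the metric requires no estimates for degenerating instantons. Its volume can be computed from the holomorphic symplectic form, and turns out to be as large as cohomology allows.

### 3.1. Extension of Kähler forms

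**Lemma 4.** *Every Kähler form $\Omega$ on $(M,I)$ extends by zero to a closed positive current on $\widetilde M$. If $[\Omega]=\mu(\beta)$, the class of the extension lies in $\theta(\beta^\sharp)+R$, and $\beta$ is of type $(1,1)$ on $X_I$.*

*Proof.* Choose a finite surjective morphism $p\colon\overline M\to\mathbb P^{2n}$. The set $A=p(\overline M\setminus M)$ has codimension at least two. Hence the closed positive $(1,1)$-current $p_*\Omega$ on $\mathbb P^{2n}\setminus A$ extends to a closed positive current $S$ on $\mathbb P^{2n}$ [15].

Pulling back local potentials, we obtain a closed positive current $(p\pi)^*S$ on $\widetilde M$. Over the part of $\mathbb P^{2n}\setminus A$ where $p$ is unramified, this current dominates $\Omega$. So $\Omega$ has finite mass on $\widetilde M$, and its extension by zero is closed by the Skoda–El Mir theorem [11, Chapter III].

The remaining claims follow from (2), since $R$ consists of $(1,1)$-classes and $\theta$ is a Hodge isometry. ∎

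### 3.2. The Monge–Ampère equation

For a closed positive $(1,1)$-current $T$ on $\widetilde M$, let $\langle T^{2n}\rangle$ be its non-pluripolar Monge–Ampère measure. We use two results.

**P1** ([8, §1 and Theorem A]). The mass of $\langle T^{2n}\rangle$ is at most $\operatorname{vol}[T]$. If equality holds and the volume is positive, then $T$ is determined by its class and by this measure.

**P2** ([7, §§3–4]). If $T$ has zero generic Lelong number along every prime divisor, then $q([T])\ge0$ and $\operatorname{vol}[T]=c_n\,q([T])^n$. Here $c_n$ is the Fujiki constant, defined by $\int x^{2n}=c_nq(x)^n$.

By G2, the form $\Omega_J+i\Omega_K$ extends to a holomorphic form $\varphi$ on $\widetilde M$. By G1, (2) and Proposition 1, its class is $\theta((\omega_J+i\omega_K)^\sharp)$. We can now give the precise form of our first result.

**Theorem 1.** *The extension by zero of $\Omega_I$ is the unique closed positive current $T$ on $\widetilde M$ such that*
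$$[T]=\theta(\omega_I^\sharp),\qquad\langle T^{2n}\rangle=(\operatorname{Re}\varphi)^{2n}.$$

*Proof.* Let $T$ be the extension. On $M$, the forms $\Omega_I^{2n}$ and $\Omega_J^{2n}$ are the same multiple of the Riemannian volume form. Since $\langle T^{2n}\rangle$ has no mass outside $M$, the second equation holds. The total mass is
$$\int_{\widetilde M}\theta(\omega_J^\sharp)^{2n}=c_n .$$

By Lemma 4 we have $[T]=\theta(\omega_I^\sharp)+D$ with $D\in R$, so that $q([T])=1+q(D)$. The current $T$ puts no mass on divisors. Hence P1 and P2 give
$$1+q(D)\ge0,\qquad c_n\le\operatorname{vol}[T]=c_n\,(1+q(D))^n .$$
As $R$ is negative definite, $D=0$. Equality therefore holds, and uniqueness follows from P1. ∎

## 4. Fourier–Mukai transforms and isometries

In this section $(X',v')$ is a second admissible pair, and primes denote the objects attached to it.

### 4.1. Construction of isometries

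*Proof of Theorem 2.* The planes $\Pi$ and $\Pi'$ are oriented by the triples with $IJ=K$. The map $x\mapsto x^\vee$ takes the plane of $(X',v')$ to that of $(X',v'^\vee)$ and reverses the orientation. Since dualization is an isomorphism, we may assume that $\gamma\colon\Pi\to\Pi'$ preserves it.

Choose $(I,J,K)$ with $X_I$ projective, and let $(I',J',K')$ be its image under $\gamma$. Then $\gamma$ is a Hodge isometry. The lattice $N'_{I'}=\gamma(N_I)$ has two positive directions, so that $\operatorname{NS}(X'_{I'})$ has one. Hence $X'_{I'}$ is projective.

By Lemma 2, the closures of the chambers $\gamma(\mathcal C_0)$ and $\mathcal C_0'$ both contain $v'$. So there is a product $w$ of reflections in roots of $N'\cap v'^\perp$ with $w\gamma(\mathcal C_0)=\mathcal C_0'$. The isometry $w$ fixes $v'$ and every point of $\Pi'$.

For $u\in\mathcal C_0$, the isometry $w\gamma$ takes $Z_u$ to $Z'_{w\gamma u}$. By B2 it is induced by a twisted Fourier–Mukai equivalence $\Phi$ taking $\sigma_u$ to $\sigma'_{w\gamma u}$. For $\tau$ generic and close to $\sigma_u$, we obtain an isomorphism
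$$f_\Phi\colon M_\tau(v)\to M_{\Phi\tau}(v'),\qquad f_\Phi^*\circ\theta_{\Phi\tau}\circ w\gamma=\theta_\tau .\tag{3}$$
By Lemma 1 it maps $M$ onto $M'$.

The holomorphic forms $f_\Phi^*\varphi'$ and $\varphi$ have the same class by (3), so they coincide. The currents $f_\Phi^*T'$ and $T$ then have the same class and the same Monge–Ampère measure. By Theorem 1 they are equal. Thus $f_\Phi$ matches all three Kähler forms, and is an isomorphism of hyperkähler manifolds. ∎

The nonemptiness of $M'$ was needed only to compare the chambers. If $N$ contains no roots, it follows from the argument.

### 4.2. Algebraicity of isometries

We first deal with the last sentence of Theorem 3.

**Lemma 5.** *If $M$ is not flat, the parallel endomorphisms of $TM$ are spanned by $1,I,J,K$. Consequently, every Riemannian isometry $M\to M'$ is an isomorphism of hyperkähler manifolds.*

*Proof.* The algebra of parallel endomorphisms is $\mathbb H\otimes\mathcal Z$, where $\mathcal Z$ consists of those commuting with $I,J,K$. The algebra $\mathcal Z$ is closed under adjoints.

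A symmetric $S\in\mathcal Z$ gives a holomorphic two-form $\varphi(S\,\cdot,\cdot)$ on $(M,I)$. The variety $\overline M$ has canonical singularities, and $\overline M\setminus M$ has codimension at least two. So this form extends to $\widetilde M$ by [14, Theorem 1.4]. It is then a multiple of $\varphi$, and $S$ is a scalar.

Suppose that $A\in\mathcal Z$ is skew and nonzero. Since $A^2$ is a scalar, we may assume that $A^2=-1$. Then $IA$ is a parallel symmetric involution, whose eigenbundles $T_\pm$ split $M$ locally as a Riemannian product. They are exchanged by $J$. For $x,y\in T_+$, the curvature operator of $x,y$ vanishes on $T_-$ and commutes with $J$, so it vanishes. The same holds for $x,y\in T_-$, and $M$ is flat. ∎

Let $V\subset H^2(X,\mathbb Q)$ be the smallest rational subspace whose real span contains $\Sigma$. The space $V^\sharp$ is orthogonal to the nondegenerate lattice $N$. By (2) and Proposition 1, $\mu$ is therefore injective on $V$. Its image is the smallest rational subspace of $H^2(M,\mathbb Q)$ whose real span contains the three Kähler classes.

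**Proposition 2.** *Let $f\colon M\to M'$ be an isomorphism of hyperkähler manifolds. There are complex structures $I$ and $I'=f_*I$ for which both $X_I$ and $X'_{I'}$ are projective. For these, $f$ is the restriction of a birational map $\widetilde M\dashrightarrow\widetilde M'$.*

*Proof.* By the description of $\mu(V)$, there is a rational linear isomorphism $\psi\colon V'\to V$ with $\mu\psi=f^*\mu'$. It takes $\Sigma'$ to $\Sigma$. We do not know yet that it is an isometry.

Choose $h\in V$ so close to a nonzero vector of $\Sigma$ that both $h$ and $h'=\psi^{-1}h$ have positive square. Let $I$ be a complex structure for which $h$ is of type $(1,1)$, and put $I'=f_*I$. Then $X_I$ is projective. To prove the same for $X'_{I'}$, we show that $h'$ is of type $(1,1)$.

Let $\beta\in V'_{\mathbb R}\cap H^{1,1}(X'_{I'})$ be close to $\omega'_{I'}$. If a hyperplane $\xi^\perp$ of G3 contains $\omega'_{I'}$, then $\xi$ is orthogonal to $\Sigma'$. Being rational, $\xi$ is orthogonal to $V'$, and so to $\beta$. By local finiteness, $\beta$ and $\omega'_{I'}$ define the same stable bundles.

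Apply G1 and G2 to the Ricci-flat metric on $X'_{I'}$ in the ray of $\beta$. We find that $\mu'(\beta)$ is the class of a Kähler form on $(M',I')$. Hence $\mu(\psi\beta)$ is the class of a Kähler form on $(M,I)$, and $\psi\beta$ is of type $(1,1)$ by Lemma 4. It follows that
$$\psi\big(V'_{\mathbb R}\cap H^{1,1}(X'_{I'})\big)\subset V_{\mathbb R}\cap H^{1,1}(X_I).$$
Both sides have codimension two in $V_{\mathbb R}$, so they are equal. Thus $h'$ is of type $(1,1)$, and $X'_{I'}$ is projective.

A rational function on $\widetilde M'$ pulls back under $f$ to a meromorphic function on $M$. By Proposition 1 and Levi's extension theorem, it extends to $\overline M$ and is rational. The same applies to $f^{-1}$, so $f$ is birational. ∎

### 4.3. The Torelli theorem

For a projective manifold of $K3^{[n]}$ type, let $W$ be the group of isometries of $H^2$ generated by the reflections in prime divisors of negative square. We recall what is needed about birational maps.

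**T1** ([25, §9], [3, §3]). A birational map $f\colon M_\tau(v)\dashrightarrow M_{\tau'}(v')$ is an isomorphism in codimension one. There is an isometry $\gamma\colon\Lambda\to\Lambda'$ with $\gamma v=\pm v'$ and $f^*\theta_{\tau'}\gamma=\theta_\tau$.

**T2** ([25, §§6, 9], [4], [16]). The group $W$ contains the reflections in all algebraic classes of square $-2$. A birational automorphism whose action on $H^2$ belongs to $W$ is the identity.

**T3** ([3, §10]). Suppose that two generic stability conditions are joined by a path along which some object of class $v$ remains stable. Then the birational map which identifies the common stable objects intertwines the two Mukai homomorphisms, up to an element of $W$.

*Proof of Theorem 3.* By Lemma 5 it suffices to treat an isomorphism $f$. Choose $I,I'$ as in Proposition 2, and generic $\tau,\tau'$ close to $\sigma_{u_0},\sigma'_{u_0'}$. Write $\theta,\theta'$ for their Mukai homomorphisms, and let $\gamma$ be given by T1.

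The birational map $f$ matches the divisors outside $M$ with those outside $M'$, so that $f^*R'=R$. Let $\omega\in\Sigma$ and $\omega'\in\Sigma'$ correspond under $f$. The classes $\theta(\omega^\sharp)$ and $f^*\theta'(\omega'^\sharp)$ have the same restriction to $M$, so their difference lies in $R$. Both are orthogonal to $R$, which is definite. They are therefore equal, that is,
$$\gamma(\omega^\sharp)=\omega'^\sharp .$$
So one of the isometries $\pm\gamma$ takes $(v,\Pi)$ to $(v',\Pi')$.

It remains to identify $f$. The derived dual takes $\sigma'_{u_0'}$ to the corresponding stability condition for $(X',v'^\vee)$; see [3, §2]. It thus extends dualization to an isomorphism of compact moduli spaces, whose isometry in T1 is $x\mapsto-x^\vee$. Composing $f$ with dualization if necessary, we may assume that $\gamma v=v'$.

The map $\gamma$ preserves the orientation of $\Pi$, because $f$ preserves the relation $IJ=K$. Section 4.1 then gives a Fourier–Mukai isomorphism $f_\Phi$ satisfying (3). We regard it as a birational map to $M_{\tau'}(v')$.

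By Lemma 1, the objects of $M'$ are stable along the connected family $\sigma'_{u'}$. So T3 gives $\theta_{\Phi\tau}=w_1\theta'$ with $w_1\in W$. By T2 we have $\theta'w=w_2\theta'$ with $w_2\in W$. Comparing (3) with $f^*\theta'\gamma=\theta$, we find
$$f^*=f_\Phi^*\,w_1w_2 .$$
Thus $f\circ f_\Phi^{-1}$ acts on $H^2$ by an element of $W$. By T2 it is the identity. ∎

### 4.4. Recovering the surface and the rank

By the Torelli theorem for Ricci-flat metrics, the pair $(H^2(X,\mathbb Z),\Sigma)$ determines $X$ up to isometry. Every positive three-plane orthogonal to no root occurs in this way [5, Chapter 12].

**Corollary 1.** *Let $(X,v)$ be admissible. The surfaces $X'$ in admissible pairs with $M(X',v')\simeq M(X,v)$ fall into finitely many isometry classes.*

*Proof.* Let $\gamma$ be given by Theorem 3, and put $e=\gamma^{-1}(\varrho')$. This is a primitive isotropic vector of $N$. The surface $X'$ is determined by the lattice $e^\perp/\mathbb Ze$ and the image of $\Pi$ in it.

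The isometries of $N$ which act trivially on its discriminant group extend to isometries of $\Lambda$ fixing $\Pi$. They form an arithmetic group, which has finitely many orbits of primitive isotropic vectors. ∎

**Corollary 2.** *Assume that no nonzero class in $H^2(X,\mathbb Z)$ is anti-selfdual, as happens for a generic metric. Let $v=(r,0,r-k)$ be the Mukai vector of an $SU(r)$-bundle of charge $k$. If $(X,v)$ and $(X',v')$ are admissible and have isomorphic moduli spaces, then $X'$ is isometric to $X$, and $v'=(r,0,r-k)$ up to tensoring by a smooth line bundle.*

*Proof.* Here $N=H^0\oplus H^4$ is the unimodular hyperbolic plane, and so is $N'=\gamma(N)$. The isotropic lines of $N'$ are spanned by $\varrho'$ and $e^{B'}$. Unimodularity forces $B'$ to be integral. After tensoring we may thus assume that $v'=(r',0,r'-k')$.

Since $\gamma$ matches the isotropic lines, we have $\{r,k-r\}=\{r',k'-r'\}$. The class $(1,0,1)$ of the trivial line bundle is simple, so (1) gives $k\ge2r$ and $k'\ge2r'$. Hence $r=r'$ and $k=k'$. Finally, $\gamma$ restricts to an isometry $H^2(X,\mathbb Z)\to H^2(X',\mathbb Z)$ taking $\Sigma$ to $\Sigma'$. ∎

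In general the rank cannot be recovered. Take a basis $c,\xi$ of a primitive sublattice of the K3 lattice, with $c^2=c\cdot\xi=0$ and $\xi^2=-4$. Let $X$ carry a metric whose integral anti-selfdual classes are exactly the multiples of $\xi$.

**Corollary 3.** *For this surface and each $s\ge1$, the moduli spaces with Mukai vectors*
$$v_j=\big(2+8sj^2,\ (1+4sj^2)\,c+2sj\,\xi,\ -s\big),\qquad j\in\mathbb Z,$$
*are nonempty and are all isomorphic.*

*Proof.* All the $v_j$ define the same plane $\Pi$. The lattice $N$ has the basis $e=(2,c,0)$, $\varrho$, $\xi$. All its products are even and all its squares are divisible by four. In particular, it has no roots.

We first show that $M(X,v_0)$ is not empty. Every simple class lies in the closure of $\mathcal C$, and so pairs nonnegatively with $v_0$. No class of $N$ pairs to one with $v_0$. The proof of Lemma 3 therefore applies without assuming nonemptiness. If all objects of $M_\tau(v_0)$ were strictly $\sigma_u$-semistable, this manifold would be covered by curves of S-equivalent objects. That contradicts the bigness of the class $\ell$ in the proof of Proposition 1.

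The integral isometry
$$\gamma_j(x)=x+j\langle x,e\rangle\,\xi+\big(2j^2\langle x,e\rangle-j\langle x,\xi\rangle\big)\,e$$
fixes $\Pi$ pointwise and takes $v_0$ to $v_j$. We conclude by Theorem 2 and the remark after its proof. ∎

**Final remarks.** Taking $(X',v')=(X,v)$, Theorem 3 shows that every automorphism of the hyperkähler manifold $M(X,v)$ comes from a Fourier–Mukai transform and possibly dualization, whether or not it is induced by an isometry of $X$.

Two questions are not settled here. First, our arguments do not cover nonprimitive Mukai vectors, for which the compact moduli spaces are singular and B3, P2 and T1–T3 would all need substitutes. Second, we do not know whether an admissible moduli space can be flat. If none can, Theorem 3 holds for all Riemannian isometries.
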